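\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fix}{\mathrm{Fix}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Finite actions on spaces of nonpositively curved metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold and $\Met(M)$ its space of Riemannian metrics of nonpositive sectional curvature. For any $n\geq 4$, any finite group $H$, and any finite $H$-complex $B$, we construct an $n$-manifold $M$ with a free $H$-action such that $\Met(M)$ equivariantly dominates $B$. As an application, the Nielsen realization problem for nonpositively curved manifolds has a negative answer in every dimension at least four, even if the manifold may be changed within its homotopy type. Dimension four is the least possible for orientation-preserving actions. We also construct involutions that are arbitrarily close to isometries and yet preserve no nonpositively curved metric.
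\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed smooth manifold and $\Met(M)$ its space of smooth metrics of nonpositive sectional curvature, with the $C^\infty$ topology. The \emph{marked length spectrum} of such a metric assigns to each conjugacy class in $\pi_1M$ the length of its closed geodesics. We write $\Spec(M)$ for the set of marked length spectra of all closed nonpositively curved manifolds $N$ equipped with an isomorphism $\pi_1M\to\pi_1N$. The group $\Out(\pi_1M)$ acts on $\Spec(M)$, and there is a natural map $\Met(M)\to\Spec(M)$.

The Nielsen Realization Problem for nonpositive curvature supposes that $\Met(M)\neq\emptyset$ and asks whether every finite subgroup $H\leq\Out(\pi_1M)$ is induced by isometries of some metric in $\Met(M)$. It goes back to Schoen and Yau \cite{SY79} and appears in this form as \cite[Question 1.1]{TZ26}. The answer is yes for surfaces, by Kerckhoff's theorem \cite{Ker83}. In dimension three the essential point is to find an invariant metric for a given smooth action. Following earlier work on nonpositively curved $3$-manifolds \cite{Lee95,KL96}, Tshishiku and Zou recently did this:

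\begin{theorem}[\cite{TZ26}]\label{t:TZ}
Every finite group of orientation-preserving diffeomorphisms of a closed orientable nonpositively curved $3$-manifold preserves a nonpositively curved metric.
\end{theorem}

In high dimensions there are obstructions from manifold topology. Farrell and Jones \cite{FJ90} found exotic smoothings of hyperbolic manifolds with outer automorphisms that are induced by no diffeomorphism. Block and Weinberger \cite{BW08} found aspherical manifolds with finite groups of outer automorphisms that come from no topological action. Also, in dimensions at least five the standard torus finitely covers exotic tori \cite[\S15A]{Wal70}, and these carry no nonpositively curved metric. In each case either the action fails to exist, or the obstruction disappears after a change of smooth structure. To our knowledge the problem was open in dimension four. We also know of no earlier example, in any dimension, of a smooth finite action on a nonpositively curved manifold $M$ with no fixed point in $\Spec(M)$.

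In this paper we show that, from dimension four on, a finite group can act on $\Met(M)$ with any prescribed complexity. The following is the Main Theorem \ref{t:main}.

\begin{theorem}[Every finite complex occurs]\label{t:intro1}
Let $n\geq4$, let $H$ be a finite group, and let $B$ be a nonempty finite simplicial complex with a simplicial $H$-action. There are a closed oriented $n$-manifold $M$, a free orientation-preserving smooth action of $H$ on $M$, and continuous $H$-equivariant maps
\[B\longrightarrow\Met(M)\longrightarrow\Spec(M)\longrightarrow B\]
whose composition is equivariantly homotopic to the identity. The middle map is the natural one.
\end{theorem}

Taking $B$ to be a finite set, we find that Theorem \ref{t:TZ} is sharp.

\begin{theorem}[Failure of Nielsen realization]\label{t:intro2}
For every $n\geq4$ and every nontrivial finite group $H$, there is a closed nonpositively curved $n$-manifold $M$ with a free orientation-preserving smooth $H$-action such that:
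\begin{enumerate}
\item $H$ injects into $\Out(\pi_1M)$;
\item no nontrivial element of $H$ is induced by an isometry of a closed nonpositively curved manifold homotopy equivalent to $M$;
\item $M/H$ is not homotopy equivalent to a closed nonpositively curved manifold.
\end{enumerate}
\end{theorem}

In fact one can prescribe exactly which subgroups of $H$ are realizable (Theorem \ref{t:families}).

Theorem \ref{t:intro1} has content even when $H$ is trivial. The map to $\Spec(M)$ factors through the quotient of $\Met(M)$ by the diffeomorphisms homotopic to the identity, which is the analogue of Teichm\"uller space. So already in dimension four this quotient can be disconnected, and its homology can contain that of any finite complex as a summand. Farrell and Ontaneda \cite{FO09,FO15} found nontrivial topology in spaces of negatively and nonpositively curved metrics in high dimensions. Their classes come from diffeomorphism groups, whereas ours are detected by lengths of closed geodesics.

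For a surface, Durham \cite{Dur14} proved that a point of Teichm\"uller space with a bounded $H$-orbit lies a bounded distance from a fixed point. In dimension four, even an arbitrarily small orbit does not force a fixed point to exist.

\begin{theorem}[Almost-fixed metrics without fixed metrics]\label{t:intro3}
For every $n\geq4$ and $\epsilon>0$, there is a closed nonpositively curved $n$-manifold $M$ with a free smooth involution that is $(1+\epsilon)$-bilipschitz and fixes no point of $\Spec(M)$.
\end{theorem}

Our approach has parallels with two themes of \cite{Dur14}. The first is the study of \emph{almost-fixed sets}, which are convex in nonpositive curvature. The second is Durham's proof that they need not be quasiconvex in Teichm\"uller space. There, building on Rafi \cite{Raf14}, he passes to a cover and controls slit tori in the different lifts of one subsurface independently. We use almost-fixed sets to constrain every metric on $M$, and independently controlled slit tori to satisfy the constraints in a cover.

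Here is an outline of the proof. Start with finitely many surfaces and a list of equalities between lengths of simple closed curves on them. In Section \ref{s:product} we encode these data in a $4$-manifold $M$, in which each surface $V$ appears as a factor of a product region. In Section \ref{s:afix} we show that every nonpositively curved metric on $M$ solves the equalities. The group $\pi_1V$ acts cocompactly on an almost-fixed set of the other factor, and in dimension four there is only room for a minimal convex subset to be a totally geodesic plane. It remains to choose the surfaces, which we do in Section \ref{s:main}. Flat tori impose linear equations on \emph{squares} of lengths. A genus two surface imposes a linear inequality on the lengths themselves, because geodesics on a surface can be cut and rejoined where they cross. Prescribing $x^2+y^2$ while bounding $x+y$ from above can force one of $x,y$ to be much smaller than the other. Conditions of this kind describe any flag complex.

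\subsection{Attributions}

The metric modification along flat tori in Section \ref{s:product} is the one familiar from graph manifolds \cite{Gro78,Lee95}. The cocompactness argument in Lemma \ref{l:afix} is standard; compare \cite{Rua01}. The proof of Proposition \ref{p:surface} follows the splitting theorems of \cite{GW71,LY72,Sch85}. Totally geodesic submanifolds were used to obstruct nonpositively curved metrics on $4$-manifolds by Davis, Januszkiewicz and Lafont \cite{DJL12} and by Stadler \cite{Sta15}. Encoding equations in elementary geometric pieces is the strategy of the universality theorems of Mn\"ev \cite{Mne88} and of Kapovich and Millson \cite{KM02}.

\section{Preliminaries}

Our reference for nonpositive curvature is \cite{BH99}, and for surfaces it is \cite{FM12}.

\subsection{Conventions and notation}

Manifolds are smooth and connected, and \emph{nonpositively curved} always refers to the sectional curvature of a smooth metric. We write $\ell(\gamma)$ for the translation length of $\gamma$ on the universal cover. In a closed nonpositively curved manifold this is the length of every closed geodesic in the class of $\gamma$. We give $\Spec(M)$ the metric
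\[d(\ell,\ell')=\sup_{\gamma\neq1}\left|\log\frac{\ell(\gamma)}{\ell'(\gamma)}\right|.\]
Metrics on $M$ that are $K$-bilipschitz have spectra at distance at most $\log K$, so $\Met(M)\to\Spec(M)$ is continuous. Diffeomorphisms act on metrics by pushing forward.

\subsection{Convex sets and flats}

We use the following facts.

\begin{theorem}\label{t:facts}
Let $X$ be a Hadamard manifold and $Y,Y'\subset X$ nonempty closed convex sets.
\begin{enumerate}
\item The function $d(\cdot,Y)$ is convex, as is the displacement function of any isometry of $X$ or of $Y$. The nearest point projection $\pi_Y$ is $1$-Lipschitz \cite[II.2.4, II.2.5, II.6.2]{BH99}.
\item If $d(\cdot,Y)$ is constant on $Y'$ and $d(\cdot,Y')$ is constant on $Y$, then $\pi_Y$ maps $Y'$ isometrically onto $Y$ \cite[II.2.12]{BH99}.
\item If $Y$ has an isometry with constant nonzero displacement, then $Y$ splits as $Y_0\times\RR$ \cite[II.6.15]{BH99}.
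\item $Y$ is a topological manifold, possibly with boundary, whose interior is a smooth totally geodesic submanifold of $X$ \cite[Theorem 1.6]{CG72}.
\item Let $\Pi$ act freely, properly and cocompactly on $X$, and let $A\cong\ZZ^d$ be a subgroup. The set where all elements of $A$ attain their minimal displacement is nonempty and splits as $X_0\times\RR^d$. The group $A$ acts trivially on $X_0$ and as a lattice of translations on $\RR^d$. If $A$ is central, then $\Pi$ preserves the splitting and acts on $\RR^d$ by translations, and $\Pi/A$ acts properly and cocompactly on $X_0$ \cite[II.7.1]{BH99}.
\end{enumerate}
\end{theorem}

On a closed oriented nonpositively curved surface, a closed geodesic homotopic to a simple curve is simple, and two such geodesics in different classes intersect minimally \cite{FHS82}. A pair of curves in minimal position is determined up to ambient isotopy by the two classes \cite{FM12}.

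\subsection{Torus factors}

The next lemma reduces all of our theorems to the case $n=4$.

\begin{lemma}[Removing a torus factor]\label{l:torus}
Let $M$ be a closed aspherical $4$-manifold. For $\ell\in\Spec(M\times T^d)$ and $\gamma\in\pi_1M$, set
\[\bar\ell(\gamma)=\lim_{j\to\infty}\frac1j\min_{z\in\ZZ^d}\ell(\gamma^jz).\]
Then $\ell\mapsto\bar\ell$ is a continuous $\Out(\pi_1M)$-equivariant map to $\Spec(M)$. It sends the spectrum of a product metric to the spectrum of its first factor.
\end{lemma}

\begin{proof}
Let $\ell$ come from a closed manifold with universal cover $X$, which has dimension $4+d$ by asphericity. The displacement function of a central element is convex and bounded, so it is constant. Hence $X=X_0\times\RR^d$ as in Theorem \ref{t:facts}(5). The torsion-free group $\pi_1M$ acts freely, properly and cocompactly on the Hadamard $4$-manifold $X_0$.

If $\gamma$ has translation length $\ell_0(\gamma)$ on $X_0$ and translates $\RR^d$ by $\tau$, then $\ell(\gamma^jz)^2=j^2\ell_0(\gamma)^2+|j\tau+z|^2$. Thus $\bar\ell=\ell_0\in\Spec(M)$. The defining formula shows that the map is $1$-Lipschitz and equivariant, and the last assertion is immediate.
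\end{proof}

\section{Product regions from linkages}\label{s:product}

In this section we turn a system of equalities between lengths of curves into a $4$-manifold. The goal is Proposition \ref{p:build}, which produces metrics on the manifold from solutions of the system.

\begin{definition}[Linkage]
A \emph{linkage} $\LL$ is a finite set of closed oriented surfaces of positive genus, each with a nonempty finite set of labelled, oriented, essential simple closed curves. These \emph{marked curves} may cross. We require that the surfaces cannot be divided into two nonempty sets with no label in common.

A \emph{realization} of $\LL$ is a nonpositively curved metric on each surface such that marked curves with the same label have the same value of $\ell$.
\end{definition}

A \emph{joint} is an ordered pair of marked curves, possibly equal, with the same label. A joint has two \emph{ends}, and each end $i$ has an associated marked curve $c_i$. For a surface $V$ of $\LL$, let $I(V)$ be the set of ends whose curves lie on $V$. Choose a closed oriented surface $\Sigma_V$ of genus $|I(V)|+1$, and disjoint simple closed curves $s_i\subset\Sigma_V$, $i\in I(V)$, whose union has connected complement. The tori
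\[T_i=c_i\times s_i\subset V\times\Sigma_V\]
are pairwise disjoint, because the $s_i$ are.

Take collar coordinates $(\theta,t)$ near $c_i$ and $(\sigma,u)$ near $s_i$, with $\theta,\sigma\in\RR/\ZZ$, so that $(\theta,\sigma,t,u)$ is positively oriented. Let $(\rho,\varphi)$ be polar coordinates in the $(t,u)$-plane. Removing a small open tube $\{\rho<\rho_0\}$ around each $T_i$ leaves a compact manifold $N_V$, which we call a \emph{block}. For each joint, glue the boundary $3$-tori at its two ends by
\begin{equation}\label{e:glue}
(\theta,\sigma,\varphi)\longmapsto(\theta,\sigma,-\varphi).
\end{equation}
The result is a closed connected oriented $4$-manifold $M(\LL)$.

Let $\Sigma_V^\circ$ be the complement in $\Sigma_V$ of disjoint open annuli around the $s_i$, wider than the tubes. We call $V\times\Sigma_V^\circ\subset M(\LL)$ the \emph{product region} of $V$. We regard a curve $c\subset V$ as the curve $c\times\{\mathrm{pt}\}$ in this region. Since $\Sigma_V^\circ$ is connected, $c_i$ is freely homotopic to the $\theta$-circle of the $3$-torus at the end $i$. So all marked curves with a given label $\lambda$ determine one conjugacy class in $\pi_1M(\LL)$, which we also call $\lambda$.

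\begin{lemma}[Centralizers]\label{l:cent}
The group $\pi_1V\times\pi_1\Sigma_V^\circ$ injects into $\pi_1M(\LL)$, and the centralizer of $\pi_1\Sigma_V^\circ$ in $\pi_1M(\LL)$ is $\pi_1V$.
\end{lemma}

\begin{proof}
Cut $M(\LL)$ along the gluing tori and the boundaries of all product regions. The pieces other than the product regions have the form $Q\times S^1$, where $Q$ is the exterior of $c\times\{0\}$ in $V\times[-1,1]$ for a marked curve $c$.

The surfaces $V\times\{\pm1\}$ are $\pi_1$-injective in $Q$, by projection to $V$. So is the boundary torus. Otherwise the loop theorem would give a compressing disk, whose boundary must be the meridian because $c$ has infinite order. Together with a meridian disk, it would form a sphere meeting $c$ once, which is impossible as $\pi_2V=0$. The boundary components of the product regions are also $\pi_1$-injective. We therefore have a graph of groups, and the first assertion follows.

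The nonabelian free group $F=\pi_1\Sigma_V^\circ$ fixes a vertex of the Bass--Serre tree. The stabilizer of any adjacent edge meets $F$ in a cyclic group, so $F$ fixes no other vertex. The centralizer of $F$ thus lies in the vertex group $\pi_1V\times F$, where it equals $\pi_1V$.
\end{proof}

We say that a finite group $H$ \emph{acts on} $\LL$ if it acts by orientation-preserving diffeomorphisms on the disjoint union of the surfaces, permuting the surfaces freely and permuting the marked curves and labels compatibly. Then $H$ also permutes the joints freely. Making the choices above on one surface from each orbit and translating them, we get a free orientation-preserving action on $M(\LL)$. An element $h\in H$ sends the conjugacy class $\lambda$ to $h\lambda$.

\begin{definition}[Collared family]
A \emph{collared family} on a surface $V$ of $\LL$ is a smooth family $g_p$ of nonpositively curved metrics, parametrized by a compact convex subset $P_V$ of a Euclidean space, in each of which every marked curve is a geodesic with a flat neighborhood. Given such a family on every surface, a point $(p_V)\in\prod_VP_V$ is \emph{matched} if the metrics $g_{p_V}$ form a realization.
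\end{definition}

\begin{proposition}[Metrics from realizations]\label{p:build}
Given collared families, there is a continuous map from the set of matched points to $\Met(M(\LL))$ under which each marked curve keeps its length. If $H$ acts on $\LL$ and permutes the families, the map can be chosen equivariant.
\end{proposition}

\begin{proof}
Give $\Sigma_V$ a nonpositively curved metric in which each $s_i$ is a geodesic of length $1$ with a flat neighborhood. To obtain one, take a hyperbolic metric in which the $s_i$ have equal lengths. In each collar, replace the warping function $\cosh u$ by a convex even function that is constant near $0$ and agrees with $\cosh u$ outside a small interval. Then rescale.

The product of this metric with $g_p$ is nonpositively curved. By compactness there is an $r>0$, independent of $V$, $i$ and $p$, such that the $r$-neighborhoods of the $T_i$ are embedded, disjoint and flat. In normal coordinates the metric on each is
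\begin{equation}\label{e:tube}
\ell_p(c_i)^2\,d\theta^2+d\sigma^2+d\rho^2+\rho^2\,d\varphi^2.
\end{equation}
These coordinates depend smoothly on $p$. Fix $p_0\in P_V$ and use its coordinates to define $N_V$, with $\rho_0=r/8$. Apply isotopy extension along the segments in $P_V$ issuing from $p_0$. This gives diffeomorphisms of $V\times\Sigma_V$, continuous in $p$, that carry the coordinates for $p_0$ to those for $p$. After pulling back by them, every metric in the family has the form \eqref{e:tube} in one fixed system of coordinates.

Choose a smooth convex function $f:[0,r]\to(0,\infty)$ that is constant on $[0,r/4]$ and equals $\rho$ on $[r/2,r]$. Replace the last term of \eqref{e:tube} by $f(\rho)^2d\varphi^2$. The tube is now the product of a flat torus and a surface of curvature $-f''/f\leq0$. Hence $N_V$ is nonpositively curved, and it is a flat product near its boundary.

At a matched point the maps \eqref{e:glue} are isometries, so we obtain a smooth nonpositively curved metric on $M(\LL)$. The $\theta$-circle at the end $i$ is a closed geodesic of length $\ell_p(c_i)$, so marked curves keep their lengths. For equivariance, make the choices on one block from each $H$-orbit and translate them.
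\end{proof}

\section{Almost-fixed sets and totally geodesic surfaces}\label{s:afix}

We now prove a converse to Proposition \ref{p:build}: every nonpositively curved $4$-manifold with the fundamental group of $M(\LL)$ gives a realization of $\LL$.

\subsection{Almost-fixed sets}

Let a group $\Gamma$ act freely, properly and cocompactly by isometries on a Hadamard manifold $X$. For a finite set $E\subset\Gamma$ and $R>0$, define
\[\Fix_R(E)=\{x\in X\mid d(x,ex)\leq R\text{ for all }e\in E\}.\]

\begin{lemma}[Almost-fixed sets are convex and cocompact]\label{l:afix}
The set $\Fix_R(E)$ is closed and convex, and the centralizer $C$ of $E$ acts on it cocompactly.
\end{lemma}

\begin{proof}
Convexity follows from Theorem \ref{t:facts}(1), and invariance under $C$ is clear. Let $K\subset X$ be compact with $\Gamma K=X$. If $\gamma K$ meets $\Fix_R(E)$, then each entry of the tuple $(\gamma^{-1}e\gamma)_{e\in E}$ moves some point of $K$ by at most $R$. By properness, only finitely many tuples arise in this way. Choose elements $\gamma_1,\dots,\gamma_j$ giving all of them. Two elements give the same tuple exactly when they lie in the same coset $C\gamma$. So $\Fix_R(E)\subset C(\gamma_1K\cup\dots\cup\gamma_jK)$.
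\end{proof}

\subsection{Recovering the surfaces}

The next proposition is where we use that the manifold is Riemannian and four-dimensional.

\begin{proposition}[Totally geodesic surfaces]\label{p:surface}
Suppose that $\dim X=4$. Let $F\leq\Gamma$ be a finitely generated nonabelian free group whose centralizer $A$ is the fundamental group of a closed oriented surface of genus at least two. Then $A$ acts cocompactly on a complete totally geodesic plane in $X$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:afix} to a generating set of $F$, with $R$ large. We get a nonempty closed convex set on which $A$ acts cocompactly. By compactness of the quotient and Zorn's lemma, it contains a minimal nonempty closed convex $A$-invariant set $Y$. Every continuous convex $A$-invariant function on $Y$ is constant, since its nonempty sublevel sets must equal $Y$.

We claim that
\begin{equation}\label{e:proj}
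\pi_Y(fy)=y\qquad\text{for all }f\in F,\ y\in Y.
\end{equation}
Since $f$ commutes with $A$, the set $fY$ is also minimal. So $d(\cdot,Y)$ is constant on $fY$, and $d(\cdot,fY)$ is constant on $Y$. By Theorem \ref{t:facts}(2), $\pi_Y\circ f$ is an isometry of $Y$. It commutes with $A$, so its displacement function is constant. If the constant were nonzero, then $Y$ would split as $Y_0\times\RR$. Such a product is either quasiisometric to a line or contains arbitrarily wide flat strips. Both are impossible, because $Y$ is quasiisometric to the hyperbolic plane. This proves \eqref{e:proj}.

Let $y$ be a point in the manifold interior of $Y$. By \eqref{e:proj}, the orbit $Fy$ lies in the image under $\exp_y$ of the normal space to $Y$ at $y$. If $\dim Y\geq3$, then $Fy$ lies on a single geodesic line. The orbit is uniformly discrete, so the number of its points within distance $j$ of $y$ would grow at most linearly in $j$. This contradicts the exponential growth of $F$. Hence $\dim Y\leq2$.

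Now $Y/A$ is a compact manifold of dimension at most two whose fundamental group is not free. It must be a closed surface. So $Y$ is a complete totally geodesic plane.
\end{proof}

\begin{corollary}[Realizations from metrics]\label{c:realize}
Suppose that $M(\LL)$ is aspherical and let $\ell\in\Spec(M(\LL))$. There is a realization of $\LL$ in which the marked curves labelled $\lambda$ have length $\ell(\lambda)$.
\end{corollary}

\begin{proof}
By asphericity, $\ell$ comes from an action on a Hadamard manifold $X$ of dimension four. For each surface $V$, the group $\pi_1V$ acts cocompactly on a totally geodesic plane $Y\subset X$. This follows from Theorem \ref{t:facts}(5) if $V$ is a torus, and from Lemma \ref{l:cent} and Proposition \ref{p:surface} otherwise.

The projection $\pi_Y$ is equivariant and $1$-Lipschitz, so translation lengths on $Y$ and on $X$ agree. By the Dehn--Nielsen theorem, the identification of fundamental groups is induced by a diffeomorphism $V\to Y/\pi_1V$. Pull back the metric by this map.
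\end{proof}

\section{Every finite complex occurs}\label{s:main}

We prove the Main Theorem \ref{t:main} in this section. The linkage is made from two kinds of surface, which we describe first. Given a realization, we write $S_\lambda$ for the square of the length of the curves labelled $\lambda$.

\subsection{Adding tori}

An \emph{adding torus} with inputs $\lambda,\lambda'$ and output $\lambda''$ is $\RR^2/\ZZ^2$ with four marked straight curves. The classes $(1,0)$ and $(0,1)$ have labels $\lambda$ and $\lambda'$. The classes $(1,1)$ and $(1,-1)$ both have label $\lambda''$.

A nonpositively curved torus is flat, and a parallelogram with equal diagonals is a rectangle. So every realization satisfies
\[S_{\lambda''}=S_\lambda+S_{\lambda'}.\]
Conversely, the rectangular metrics with side lengths in $[1,R]^2$ form a collared family. It realizes every solution of this equation whose input lengths lie in that range.

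Let $\lambda_1,\dots,\lambda_j$ be labels, with $j\geq2$ and repetitions allowed. A \emph{chain} of $j-1$ adding tori, with new labels for the partial sums, has an output whose squared length is $S_{\lambda_1}+\dots+S_{\lambda_j}$.

\subsection{Slit tori}

The second surface provides a constraint that is not convex in the squared lengths.

\begin{lemma}[The slit surface]\label{l:slit}
There is a closed genus two surface $W$ with simple closed curves $\alpha,\beta,\zeta,\omega$ such that the following hold.
\begin{enumerate}
\item There is a smooth family of nonpositively curved metrics $g_{x,y,z}$ on $W$, defined for $x,y\geq1$ and $z\geq x+y+2$. In $g_{x,y,z}$ the four curves are geodesics with flat neighborhoods, of lengths $x,y,z,1$ respectively.
\item Every nonpositively curved metric on $W$ satisfies
\[\ell(\alpha)+\ell(\beta)\leq\ell(\zeta)+\ell(\omega).\]
\end{enumerate}
\end{lemma}

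\begin{proof}
Take two unit square tori and cut each open along a vertical slit of length $1/2$. Join the resulting boundary circles by a flat cylinder of circumference $1$ and height $1$, without twisting. This is $W$.

Let $\alpha$ and $\beta$ be the horizontal circles in the two tori that are farthest from the slits, and let $\omega$ be the core of the cylinder. In each torus, take the horizontal arc that runs from the midpoint of one side of the slit around to the midpoint of the other. Join these two arcs by two straight segments crossing the cylinder, and call the resulting closed geodesic $\zeta$. It has length $4$ and meets $\omega$ twice.

The metric has four cone points of angle $3\pi$, at the ends of the slits. They lie at distance at least $1/4$ from the four curves. Near each, the metric is $d\rho^2+(3\rho/2)^2d\varphi^2$. Replace the disk $\{\rho\leq1/10\}$ by a smooth rotationally symmetric disk, with a convex warping function whose slope increases from $1$ at the center to $3/2$ near the boundary. This gives the nonpositively curved metric $g_{1,1,4}$.

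Next choose three flat annuli away from these disks: a vertical annulus in each torus missing the slit, and an annulus in the cylinder parallel to and disjoint from $\omega$. On each, let $t$ be arclength across the annulus, and let $\psi(t)\geq0$ be a bump function of integral $1$. Replace $dt^2$ by $(1+a\psi(t))^2dt^2$, where $a$ equals
\[x-1,\qquad y-1,\qquad (z-x-y-2)/2\]
on the three annuli respectively. The annuli stay flat and the four curves stay geodesic. The curve $\zeta$ crosses the first two annuli once each and the third twice, so the lengths are as stated in (1).

For (2), choose geodesic representatives of $\zeta$ and $\omega$ in the given metric. They are simple and in minimal position, so they are arranged as in the model. Thus $\omega$ cuts $\zeta$ into two arcs, one in each one-holed torus, and $\zeta$ cuts $\omega$ into two arcs. Closing up the first arc of $\zeta$ with either arc of $\omega$ gives a curve homotopic to $\alpha$. The same holds for the second arc and $\beta$. Using one arc of $\omega$ for each gives the inequality.
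\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}[Every finite complex occurs]\label{t:main}
Let $n\geq4$, let $H$ be a finite group, and let $B$ be a nonempty finite simplicial $H$-complex. There are a closed oriented $n$-manifold $M$ with a free orientation-preserving smooth $H$-action, and continuous equivariant maps
\[\Phi:B\to\Met(M),\qquad\Psi:\Spec(M)\to B,\]
such that $b\mapsto\Psi(\ell_{\Phi(b)})$ is equivariantly homotopic to the identity of $B$.
\end{theorem}

\begin{proof}
It suffices to treat $n=4$. In higher dimensions, multiply by a flat torus with trivial action and compose $\Psi$ with the map of Lemma \ref{l:torus}.

After barycentric subdivision, $B$ is a flag complex: any set of pairwise adjacent vertices spans a simplex. If $B$ is a point, replace it by an edge with trivial action. Let $m\geq2$ be the number of vertices and set $k=8m$. We write $b_v$ for the barycentric coordinates of a point $b\in B$.

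\medskip
\underline{The linkage.} We first define a linkage $\LL_0$. Its labels are the vertices $v$ of $B$, a unit label $o$, and auxiliary labels. Use two chains with the same output label to impose
\begin{equation}\label{e:sum}
\sum_vS_v=(m+k^2-1)\,S_o.
\end{equation}
For each pair $\{v,v'\}$ of distinct nonadjacent vertices, use a chain to produce a label $\lambda$ with
\begin{equation}\label{e:pair}
S_\lambda=S_v+S_{v'}+7k\,S_o.
\end{equation}
Then add a copy of $W$ in which $\alpha,\beta,\zeta,\omega$ have labels $v,v',\lambda,o$.

Let $\LL$ consist of one copy of $\LL_0$ for each $h\in H$. In the copy indexed by $h$, replace each vertex label $v$ by $hv$, keep the label $o$, and replace each auxiliary label $\lambda$ by $(h,\lambda)$. The copies share the label $o$, so $\LL$ is a linkage. The group $H$ acts on it by permuting the copies. Set $M=M(\LL)$.

\medskip
\underline{The map $\Phi$.} For $b\in B$, put
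\[S_o=1,\qquad S_v=1+(k^2-1)b_v,\]
and define the auxiliary values by the chains. Equation \eqref{e:sum} holds in every copy. All values are at least $1$ and are bounded independently of $b$.

Consider a copy of $W$, and let $x,y,z$ be the lengths assigned to $\alpha,\beta,\zeta$. The two vertices involved are not adjacent, so one of their barycentric coordinates vanishes. Hence one of $x,y$ equals $1$, and the other is at most $k$. By \eqref{e:pair},
\[(x+y+2)^2=x^2+y^2+2xy+4(x+y)+4\leq x^2+y^2+6k+8\leq z^2.\]
So $g_{x,y,z}$ is defined. For a fixed large $R$, the metrics of Lemma \ref{l:slit} with $z\leq R$ form a collared family that contains all of these.

We have thus assigned to $b$ a matched point, continuously and equivariantly. Proposition \ref{p:build} turns this assignment into $\Phi$. In particular, $M$ is aspherical.

\medskip
\underline{The map $\Psi$.} Let $\ell\in\Spec(M)$ and normalize by setting $S_\lambda=\ell(\lambda)^2/\ell(o)^2$. By Corollary \ref{c:realize}, these numbers come from a realization with $S_o=1$, and so they satisfy \eqref{e:sum} and \eqref{e:pair}. From \eqref{e:sum} we get
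\begin{equation}\label{e:max}
\max_vS_v\geq k^2/m=8k.
\end{equation}

Let $v,v'$ be distinct and nonadjacent, and let $x,y,z$ be the lengths of $\alpha,\beta,\zeta$ on their copy of $W$. Then
\[z^2=x^2+y^2+7k\leq m+k^2+7k\leq4k^2.\]
Lemma \ref{l:slit}(2) gives $x+y\leq z+1$. Squaring, we find $2xy\leq7k+2z+1\leq12k$. Therefore
\begin{equation}\label{e:min}
\min\{S_v,S_{v'}\}\leq xy\leq6k.
\end{equation}

By \eqref{e:max} and \eqref{e:min}, the vertices with $S_v>6k$ form a nonempty, pairwise adjacent set. They span a simplex because $B$ is flag. So the formula
\[\Psi(\ell)_v=\frac{\max\{S_v-6k,\,0\}}{\sum_{v'}\max\{S_{v'}-6k,\,0\}}\]
defines a point of $B$. The map $\Psi$ is continuous. It is equivariant because $h\in H$ fixes the class $o$ and sends the class $v$ to $hv$.

\medskip
\underline{The homotopy.} In the metric $\Phi(b)$, we have $S_v=1$ whenever $b_v=0$. Hence $\Psi(\ell_{\Phi(b)})$ lies in the smallest simplex containing $b$. The straight line homotopy in barycentric coordinates therefore stays in $B$, and it is equivariant.
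\end{proof}

\section{Failure of Nielsen realization}

In this section we deduce the following refinement of Theorem \ref{t:intro2}.

\begin{theorem}[Prescribing the realizable subgroups]\label{t:families}
Let $n\geq4$, let $H$ be a finite group, and let $\mathcal F$ be a nonempty family of subgroups closed under conjugation and passage to subgroups. There is a closed nonpositively curved $n$-manifold $M$ with a free orientation-preserving smooth $H$-action such that $H\to\Out(\pi_1M)$ is injective and the following are equivalent for $Q\leq H$:
\begin{enumerate}
\item $Q\in\mathcal F$;
\item $Q$ preserves a nonpositively curved metric on $M$;
\item $M/Q$ is homotopy equivalent to a closed nonpositively curved manifold;
\item there is a homotopy equivalence from $M$ to a closed nonpositively curved manifold under which every element of $Q$ is induced by an isometry.
\end{enumerate}
\end{theorem}

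\begin{proof}
Apply Theorem \ref{t:main} to the finite set $B=\coprod_{Q\in\mathcal F}H/Q$. A subgroup has a fixed point in $B$ exactly when it belongs to $\mathcal F$.

If $Q$ fixes $b\in B$, then it preserves the metric $\Phi(b)$, so (1) implies (2). Since the action is free, (2) implies (3). Given (3), pass to the cover corresponding to $\pi_1M$. Its deck transformations are isometries inducing $Q$, which gives (4). Under (4), the group $Q$ fixes some $\ell\in\Spec(M)$. It then fixes $\Psi(\ell)\in B$, which gives (1).

Finally, $B$ is discrete, so $\Psi(\ell_{\Phi(b)})=b$ for every $b$. An element of $H$ that is trivial in $\Out(\pi_1M)$ therefore acts trivially on $B$. Since $B$ contains the free orbit $H/\{1\}$, that element is the identity.
\end{proof}

Theorem \ref{t:intro2} is the case in which $\mathcal F$ contains only the trivial subgroup.

\section{Almost-fixed metrics without fixed metrics}

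We finish by proving Theorem \ref{t:intro3}. On the circle $x^2+y^2=\text{const}$, the sum $x+y$ is largest at the symmetric point $x=y$. We choose the constants so that the slit surface excludes only a short arc around that point.

\begin{proof}[Proof of Theorem \ref{t:intro3}]
By Lemma \ref{l:torus}, we may assume $n=4$. Let $\delta>0$ be small. Below, $C$ denotes an absolute constant that may change from line to line. For an integer $K$, set
\[x=\sqrt{K(1+\delta)},\qquad y=\sqrt{K(1-\delta)}.\]
Take $K$ so large that $y\geq2$ and $2\sqrt K\geq x+y+5$. Choose an integer $Z$ with
\[x+y+2\leq\sqrt Z\leq x+y+3.\]

Define a linkage $\LL_0$ as follows. Two chains produce labels $\lambda,\lambda'$ with $S_\lambda=2KS_o$ and $S_{\lambda'}=ZS_o$. An adding torus has inputs $v,v'$ and output $\lambda$. A copy of $W$ has labels $v,v',\lambda',o$ on $\alpha,\beta,\zeta,\omega$. As in the proof of Theorem \ref{t:main}, let $\LL$ consist of two copies of $\LL_0$, with $v$ and $v'$ exchanged in the second.

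Assigning lengths $x,y,1$ to $v,v',o$ gives a matched point, and hence a nonpositively curved metric on $M=M(\LL)$. On the other hand, no $\ell\in\Spec(M)$ has $\ell(v)=\ell(v')$. Indeed, by Corollary \ref{c:realize} both would equal $\sqrt K\,\ell(o)$. Lemma \ref{l:slit}(2) would then give
\[2\sqrt K\leq\sqrt Z+1\leq x+y+4,\]
contrary to the choice of $K$. It remains to find a free, nearly isometric involution that exchanges the classes $v$ and $v'$.

Consider corresponding blocks in the two copies. We view each as $V\times\Sigma_V$ with its product metric, modified in its own normal coordinates \eqref{e:tube}. We will map one block to the other by a $(1+C\delta)$-bilipschitz diffeomorphism that is the identity on the product region and, in these coordinates, near the boundary. For blocks coming from the two chains the metrics agree, and we use the identity.

For the remaining adding torus and for $W$, the two metrics on $V$ differ by exchanging $x$ and $y$. The identity of $V\times\Sigma_V$ is $(1+C\delta)$-bilipschitz between them, because $x/y$ and $(x-1)/(y-1)$ are at most $1+C\delta$. We adjust it near each $T_i$.

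If $V$ is the torus, the identity has the form $(\theta,t)\mapsto(\theta+at,\,t+a't)$ in the two systems of normal coordinates, where $|a|\,\ell(c_i)$ and $|a'|$ are at most $C\delta$. Multiply $a$ and $a'$ by a cutoff function of $\rho$ that vanishes for $\rho\leq r/2$, equals $1$ for $\rho\geq3r/4$, and has derivative at most $C/r$. Since $|t|\leq\rho$, this changes the derivative of the map by at most $C\delta$. The new map is a diffeomorphism, and it is the identity in coordinates for $\rho\leq r/2$.

If $V=W$, the explicit stretching in Lemma \ref{l:slit} shows that the identity has the form $(\theta,t)\mapsto(\chi(\theta),t)$, where $\chi$ is a circle diffeomorphism with $|\chi'-1|\leq C\delta$. This map preserves $\rho$ and $\varphi$, so it remains $(1+C\delta)$-bilipschitz after the tubes are modified. Lengthen the flat collar at every boundary component of every block by the same large amount. Along the added collar, interpolate linearly between a lift of $\chi$ and the identity, slowly enough to add at most $\delta$ to the derivative.

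Use the resulting maps from the first copy to the second, and their inverses from the second to the first. They are compatible with the gluings \eqref{e:glue}, so they define a smooth involution of $M$. It is free because it preserves no block and no joint. It exchanges the classes $v$ and $v'$, and so it fixes no point of $\Spec(M)$. It is $(1+C\delta)$-bilipschitz, and taking $\delta$ small completes the proof.
\end{proof}

\begin{remark}[Negative curvature]
The manifolds constructed here contain flat $3$-tori, and both the adding tori and the product regions depend on the presence of zero curvature. Our arguments do not decide whether a finite group acting smoothly on a closed negatively curved manifold $M$ must have a fixed point in $\Spec(M)$.
\end{remark}

\begin{thebibliography}{9999}
\bibitem[BH99]{BH99} M. Bridson, A. Haefliger. Metric spaces of non-positive curvature. Grundlehren Math. Wiss. 319, Springer, 1999.
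\bibitem[BW08]{BW08} J. Block, S. Weinberger. On the generalized Nielsen realization problem. Comment. Math. Helv. 83 (2008), 21--33.
\bibitem[CG72]{CG72} J. Cheeger, D. Gromoll. On the structure of complete manifolds of nonnegative curvature. Ann. of Math. 96 (1972), 413--443.
\bibitem[DJL12]{DJL12} M. Davis, T. Januszkiewicz, J.-F. Lafont. $4$-dimensional locally CAT(0)-manifolds with no Riemannian smoothings. Duke Math. J. 161 (2012), 1--28.
\bibitem[Dur14]{Dur14} M. G. Durham. Elliptic actions on Teichm\"uller space. arXiv:1412.8559.
\bibitem[FHS82]{FHS82} M. Freedman, J. Hass, P. Scott. Closed geodesics on surfaces. Bull. London Math. Soc. 14 (1982), 385--391.
\bibitem[FJ90]{FJ90} F. T. Farrell, L. E. Jones. Smooth nonrepresentability of $\mathrm{Out}\,\pi_1M$. Bull. London Math. Soc. 22 (1990), 485--488.
\bibitem[FM12]{FM12} B. Farb, D. Margalit. A primer on mapping class groups. Princeton University Press, 2012.
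\bibitem[FO09]{FO09} F. T. Farrell, P. Ontaneda. The Teichm\"uller space of pinched negatively curved metrics on a hyperbolic manifold is not contractible. Ann. of Math. 170 (2009), 45--65.
\bibitem[FO15]{FO15} F. T. Farrell, P. Ontaneda. The space of nonpositively curved metrics of a negatively curved manifold. J. Differential Geom. 99 (2015), 285--311.
\bibitem[Gro78]{Gro78} M. Gromov. Manifolds of negative curvature. J. Differential Geom. 13 (1978), 223--230.
\bibitem[GW71]{GW71} D. Gromoll, J. Wolf. Some relations between the metric structure and the algebraic structure of the fundamental group in manifolds of nonpositive curvature. Bull. Amer. Math. Soc. 77 (1971), 545--552.
\bibitem[Ker83]{Ker83} S. Kerckhoff. The Nielsen realization problem. Ann. of Math. 117 (1983), 235--265.
\bibitem[KL96]{KL96} M. Kapovich, B. Leeb. Actions of discrete groups on nonpositively curved spaces. Math. Ann. 306 (1996), 341--352.
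\bibitem[KM02]{KM02} M. Kapovich, J. Millson. Universality theorems for configuration spaces of planar linkages. Topology 41 (2002), 1051--1107.
\bibitem[Lee95]{Lee95} B. Leeb. $3$-manifolds with(out) metrics of nonpositive curvature. Invent. Math. 122 (1995), 277--289.
\bibitem[LY72]{LY72} H. B. Lawson, S.-T. Yau. Compact manifolds of nonpositive curvature. J. Differential Geom. 7 (1972), 211--228.
\bibitem[Mn\"e88]{Mne88} N. Mn\"ev. The universality theorems on the classification problem of configuration varieties and convex polytopes varieties. Lecture Notes in Math. 1346, Springer, 1988, 527--543.
\bibitem[Raf14]{Raf14} K. Rafi. Hyperbolicity in Teichm\"uller space. Geom. Topol. 18 (2014), 3025--3053.
\bibitem[Rua01]{Rua01} K. Ruane. Dynamics of the action of a CAT(0) group on the boundary. Geom. Dedicata 84 (2001), 81--99.
\bibitem[Sch85]{Sch85} V. Schroeder. A splitting theorem for spaces of nonpositive curvature. Invent. Math. 79 (1985), 323--327.
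\bibitem[Sta15]{Sta15} S. Stadler. An obstruction to the smoothability of singular nonpositively curved metrics on $4$-manifolds by patterns of incompressible tori. Geom. Funct. Anal. 25 (2015), 1575--1587.
\bibitem[SY79]{SY79} R. Schoen, S.-T. Yau. Compact group actions and the topology of manifolds with non-positive curvature. Topology 18 (1979), 361--380.
\bibitem[TZ26]{TZ26} B. Tshishiku, Z. Zou. Finite group actions on nonpositively curved $3$-manifolds. arXiv:2610.10730.
\bibitem[Wal70]{Wal70} C. T. C. Wall. Surgery on compact manifolds. Academic Press, 1970.
\end{thebibliography}

\end{document}
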